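\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
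\newtheorem{rqu}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[A Dobrowolski bound over fields of division points]{A Dobrowolski bound over fields of division points of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a point of infinite order on $\G_m$ or on an elliptic curve with complex multiplication, and let $ny=P$. We bound from below the height of a point of degree $d$ over the field of definition of $y$, lying on any group of these two kinds and independent of $P$. The bound is $c\,d^{-1}(\log 2d+w(n))^{-73}$, where $w(n)$ is the sum of $(\log\ell)/\ell$ over the Wieferich primes $\ell$ dividing $n$. In particular $w(n)\le\log\log 3n+O(1)$.

This proves the weak form of R\'emond's conjecture, in all degrees, for torsion-free groups of rank one which may be infinitely divisible by every non-Wieferich prime. On an elliptic curve these primes include a set of density $1/2$. It also proves Plessis's conjecture for these groups on products of tori and CM elliptic curves.
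\end{abstract}

\maketitle

\section{Introduction.}
We use the following notation throughout.
\begin{itemize}
\item $k$ is a number field, $\overline{k}$ an algebraic closure and $k^\ab$ its maximal abelian extension. For a finite place $v$, the maximal unramified extension of $k_v$ is $k_v^\nr$.
\item An \emph{elementary group} is either $\G_m$ or an elliptic curve with complex multiplication. Group laws are written additively, except in formulas specific to $\G_m$.
\item $\hh$ is the Weil height on $\G_m$, and the N\'eron--Tate height attached to the divisor $(0)$ on an elliptic curve. Thus $\hh(\varphi x)=\deg\varphi\cdot\hh(x)$ for every isogeny $\varphi$.
\item For a subgroup $\Gamma$ of a semi-abelian variety $\G$, the field of definition of its points is $k(\Gamma)$. The group $\Gamma_\sat$ consists of the points having a non-zero multiple in $\End(\G)\cdot\Gamma$.
\end{itemize}

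R\'emond's generalisation of Lehmer's problem \cite[Conjecture 3.4]{Re} comes in several strengths. In dimension one, its weak form reads as follows.

\begin{conj}[R\'emond]\label{conj 1}
Let $B$ be $\G_m$ or an elliptic curve over $k$, let $\Gamma\subset B(\overline k)$ have finite rank and let $\varepsilon>0$. There is $c>0$ such that
\[\hh(Q)\ge c\,[k(\Gamma,Q):k(\Gamma)]^{-1-\varepsilon}\qquad\text{for all }Q\in B(\overline k)\setminus\Gamma_\sat.\]
\end{conj}

The case $Q\in B(k(\Gamma))$ is called the degree one form. Plessis \cite{Pl} proposed a version of it in which tori and abelian varieties are mixed.

\begin{conj}[Plessis]\label{conj 2}
Let $\G=\G_m^r\times A$, with $A$ an abelian variety over $k$, and let $\Gamma\subset\G(\overline k)$ have finite rank. The canonical height has a positive lower bound on $\G(k(\Gamma))\setminus\Gamma_\sat$.
\end{conj}

For elementary groups, Conjecture \ref{conj 1} is known in rank zero by the next theorem, which we shall use.

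\begin{thm}[Amoroso--Zannier \cite{AZ}; Ratazzi \cite{Ra}]\label{thm AZ}
Let $H$ be an elementary group over $k$. There is $c>0$ such that every point $Q\in H(\overline k)$ of infinite order and of degree $e$ over $k^\ab$ satisfies $\hh(Q)\ge c\,e^{-1}(\log 2e)^{-13}$.
\end{thm}

Much less is known in positive rank; see \cite{Gr} for a discussion. Amoroso \cite{Am} and Plessis \cite{Pl} obtained height gaps over towers of $p$-power roots of one number. Conti, Del Corso, Plessis and Terracini \cite{CDPT} treat groups of any rank in $\G_m$ and finitely many primes, under a local condition. These results concern the degree one form, and their constants depend on the primes used. Checcoli and Dill \cite{CD} proved a freeness statement implied by Conjecture \ref{conj 2}.

When all primes are allowed, one can apply the theorem of Amoroso and David \cite{AD} to the point $(2^{1/n},\alpha)$. If $\alpha$ has degree $d$ over $\Q(2^{1/n})$ and is multiplicatively independent of $2$, this gives
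\begin{equation}\label{eq AD}
h(\alpha)\ge c\,d^{-1}(\log 3nd)^{-\kappa}
\end{equation}
with absolute constants $c,\kappa$. Nothing is left of \eqref{eq AD} when $n\to\infty$. Our aim is to remove $\log n$ from it. Only the following primes will still contribute.

\begin{defn}\label{def W}
Let $B$ be an elementary group over $k$ and let $P\in B(k)$ have infinite order. A prime $\ell$ is a \emph{Wieferich prime} for $P$ if there is a place $v\mid\ell$ of $k$ such that $P\in\ell B(k_v^\nr)$ and, when $B$ is an elliptic curve, $B$ has good ordinary reduction at $v$. We write $\W$ for the set of these primes, and
\[w(n)=\sum_{\ell\mid n,\ \ell\in\W}\frac{\log\ell}{\ell}.\]
\end{defn}

For $P=2\in\G_m(\Q)$ and $\ell$ odd, the condition is $2^{\ell-1}\equiv1\bmod\ell^2$.

\begin{thm}\label{thm main}
Let $B$ and $H$ be elementary groups over $k$ and let $P\in B(k)$ have infinite order. Let $\Lambda\subset H(\overline k)$ be the group of points having a non-zero multiple in $\Hom_{\overline k}(B,H)\cdot P$. There is $c>0$ with the following property. If $n\ge1$, if $ny=P$, and if $Q\in H(\overline k)\setminus\Lambda$ has degree $d$ over $k(y)$, then
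\[\hh_\Lambda(Q):=\inf_{x\in\Lambda}\hh(Q-x)\ \ge\ \frac{c}{d\,\bigl(\log 2d+w(n)\bigr)^{73}}.\]
\end{thm}

\begin{rqu}
Dividing a fixed point outside $\Lambda$ shows that the exponent of $d$ is optimal. We have not optimised the exponent $73$. Since $w(n)\le\log\log3n+O(1)$, the theorem replaces $\log n$ by $\log\log n$ in \eqref{eq AD} for every $n$.
\end{rqu}

Now let $\Gamma\subset B(\overline k)$ be torsion-free of rank one. Choose $P\in\Gamma\setminus\{0\}$, enlarge $k$ so that $P\in B(k)$, and let $S(\Gamma)$ be the set of primes $\ell$ with $P\in\ell\Gamma$. Consider the condition
\begin{equation}\label{eq W}
\sum_{\ell\in S(\Gamma)\cap\W}\frac{\log\ell}{\ell}<\infty.
\end{equation}
Another choice of $P$ or $k$ changes only finitely many terms of this sum.

\begin{cor}\label{cor main}
Let $B$ be an elementary group and let $\Gamma\subset B(\overline k)$ be a torsion-free group of rank one satisfying \eqref{eq W}.
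\begin{enumerate}[i)]
\item Conjecture \ref{conj 1} holds for $\Gamma$. More precisely, $\hh(Q)\ge c\,d^{-1}(\log2d)^{-73}$ for every $Q\notin\Gamma_\sat$ of degree $d$ over $k(\Gamma)$.
\item Suppose that $B$ is a subgroup of $\G=\G_m^r\times A$, where $A$ is isogenous to a product of CM elliptic curves. Then Conjecture \ref{conj 2} holds for $\G$ and $\Gamma$.
\end{enumerate}
\end{cor}

\begin{proof}
The group $\Gamma$ is an increasing union of groups $\Z y$ with $ny=P$, where all prime factors of $n$ lie in $S(\Gamma)$. By \eqref{eq W}, $w(n)$ is bounded along this union. Any point has the same degree over $k(\Gamma)$ as over $k(y)$ for $n$ large enough. Theorem \ref{thm main} with $H=B$ now gives i).

For ii), enlarge $k$ and choose an isogeny from $\G$ to a product of elementary groups. Let $x\in\G(k(\Gamma))$ have small enough height. Applying the theorem to each coordinate of its image, we find that a non-zero multiple of $x$ lies in $\Hom(B,\G)\cdot P$. As $B$ is a direct factor of $\G$ up to isogeny, $x\in\Gamma_\sat$.
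\end{proof}

Condition \eqref{eq W} allows $\Gamma$ to be infinitely divisible by all non-Wieferich primes, and in addition by any set of primes with $\sum(\log\ell)/\ell<\infty$. On a CM elliptic curve it allows all supersingular primes, which have density $1/2$.

\begin{rqu}
We do not prove the two conjectures in full. For $\Gamma\simeq\Q$, condition \eqref{eq W} would follow if there were $O(x/(\log x)^3)$ Wieferich primes up to $x$. This is expected, but we cannot prove it, so in that case our unconditional bound retains a power of $\log\log n$. Moreover $\Gamma$ is torsion-free, and we obtain no height gap in $\Q(\mu_\infty,2^{1/2},2^{1/3},\dots)$.
\end{rqu}

The proof extrapolates an auxiliary section with a Frobenius congruence, as in \cite{Do,La,AD,DH}. In that method each derivative in the direction of $y$ costs $\log n$ at the archimedean places. We recover this cost at the finite places. The leading Taylor coefficient of a section turns out to be divisible by a power of the annihilator of the K\"ahler differential $dy$, and this divisibility adds to the one coming from Frobenius (Lemma \ref{lmm finite}).

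The idea that a large discriminant reduces the logarithmic loss in Dobrowolski's theorem is due to Matveev \cite{Ma}. The differentials of torsion points were computed by Fontaine \cite{Fo}. For $\G_m$, the invariant $J$ of Section \ref{section 3} is a relative version of one that Jha and Thangadurai \cite{JT} use for fields of bounded root discriminant. We use none of their results.

\section{Preliminaries}\label{section 2}

\subsection{Reductions}
Put $\nu=1$ if $B=\G_m$ and $\nu=2$ otherwise, so that multiplication by $n$ on $B$ has degree $n^\nu$. The only property of $d$ that we shall use is
\[[k(y,Q):k]\le d\,n^\nu.\]
It persists if we enlarge $k$ or apply isogenies to $B$ and $H$. These operations change $\W$ by a finite set and $\hh_\Lambda$ by a constant factor. So we may work over a number field $K$ for which the following holds.
\begin{itemize}
\item Either $H=B$, or $H$ and $B$ are not isogenous over $\overline K$.
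\item If $B$ or $H$ is an elliptic curve, it has good reduction everywhere, and its endomorphisms are defined over $K$ and form a maximal order.
\item There are invariant differentials $\omega_B,\omega_H$ which generate the invariant differentials of the models over $\OO_K$. On $\G_m$ we take $dx/x$.
\item With $\G=B\times H$, the fields $K(\G[p^\infty])$, for $p$ prime, are linearly disjoint over $K$ (see \cite{Se}).
\end{itemize}
We have $K(\G_\tors)\subset K^\ab$. Endomorphisms of $B$ and $H$ are viewed as elements of $\OO_K$ through their action on $\omega_B$ and $\omega_H$. From now on $c$ and $C$ are positive constants depending only on $K,B,H,P$. Their values may change from line to line.

The absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $n_v=[K_v:\Q_v]/[K:\Q]$. For an algebraic point $x$ and a function $f$ on $\overline{K_v}$-points, $\langle f(x)\rangle$ is the mean of $f$ over the $K$-conjugates of $x$.

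\begin{lmm}\label{lmm Kummer}
If $\varphi\in\End(B)$ and $\varphi y=P$, then $[K^\ab(y):K^\ab]\ge c\deg\varphi$.
\end{lmm}

\begin{proof}
By Kummer theory \cite{Ri}, \cite[Theorem 1]{Be}, the action on the division points of $P$ maps $\Gal(\overline K/K(B_\tors))$ onto an open subgroup $V$ of the adelic Tate module of $B$. The Galois action on this module contains an open group of homotheties. So some $\sigma$ acts by a scalar $u\in\widehat\Z^\times$ with $u_\ell\ne1$ for all $\ell$ and $u_\ell=-1$ for almost all $\ell$. Taking commutators with $\sigma$ shows that the image of $\Gal(\overline K/K^\ab)$ contains the open subgroup $(u-1)V$. Its image in $B[\varphi]$ therefore has bounded index.
\end{proof}

\subsection{Sections on a surface}
Let $\overline B$ be $\PP^1$ if $B=\G_m$, and $B$ otherwise. Let $L_B$ be $\OO(\infty)$ or $\OO(0)$ with its canonical metrics. At finite places they come from the smooth proper model over $\OO_K$. At an archimedean place, $-\log\|1\|$ is $\log^+|x|$ or the N\'eron function of mean zero. The associated height is $\hh$, which vanishes at $0,\infty\in\PP^1$. We use the same notation for $H$, and put $S=\overline B\times\overline H$.

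Fix positive rational numbers $a,b$. For an integer $T\ge 1$ with $aT,bT\in\Z$, put
\[L=L_B^{\otimes aT}\boxtimes L_H^{\otimes bT},\qquad E=H^0(S,L),\qquad r=\dim_KE\ge abT^2.\]
We give $E\otimes K_v$ the supremum norm $\|\cdot\|_v$, and put $h(s)=\sum_vn_v\log\|s\|_v$. Heights on subquotients of $E$ are defined in the same way from the quotient norms.

\begin{lmm}\label{lmm Siegel}
Let $E=E_0\supset\dots\supset E_m$ be subspaces, with $E_m$ of codimension $r'\le r/2$. Let $\gamma\ge0$, and suppose that every non-zero element of every $E_i/E_{i+1}$ has height at least $-\gamma$. Then $E_m$ contains $s\ne0$ with $h(s)\le2\gamma r'/r+o(T)$ as $T\to\infty$. The error term does not depend on $\gamma$ or on the subspaces.
\end{lmm}

\begin{proof}
Replace the archimedean norms by Hermitian ones. This changes heights by $O(\log r)$, and makes the normalised Arakelov degree $\widehat\deg$ additive in exact sequences. By Minkowski's theorem, a Hermitian bundle $V$ of rank $\rho$ has a non-zero vector of height at most $-\widehat\deg V/\rho+O(\log2\rho)$; see \cite[Appendix A]{Bo}. Applied to the quotients, this gives
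\[\widehat\deg E_m\ge\widehat\deg E-\gamma r'-O(r\log r).\]
The canonical metrics are semipositive and $S$ has canonical height zero. The arithmetic Hilbert--Samuel formula \cite[Theorem 1.7]{Zh} thus gives $\widehat\deg E=o(T^3)$. It remains to apply Minkowski's theorem to $E_m$.
\end{proof}

\begin{lmm}\label{lmm curve}
Let $s\in E\setminus\{0\}$. Let $W$ be a $K$-irreducible component of $\dv s$, of multiplicity $\mu$ and of degree $\beta\ge1$ over $\overline B$. Suppose that $W$ meets $\G$ and that $W\cap\G$ is not a union of torsion cosets. Then $h(s)\ge c\,\mu\,(\log2\beta)^{-13}$.
\end{lmm}

\begin{proof}
By the Manin--Mumford theorem for semi-abelian varieties \cite{Hi}, $W$ contains finitely many torsion points. It also has finitely many points outside $\G$. So we can choose $\tau\in B_\tors$ such that the restriction $s_\tau$ of $s$ to $\{\tau\}\times\overline H$ is non-zero, and such that $W$ contains a point $(\tau,R)$ with $R\in H(\overline K)$ of infinite order.

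As $\hh(\tau)=0$, Jensen's formula and its elliptic analogue express the sum of the heights of the zeros of $s_\tau$ as the weighted sum, over all places, of the means of $\log\|s_\tau\|$ for the canonical measures. This sum is therefore at most $h(s)$.

The point $\tau$ is defined over $K^\ab$. Hence $R$ has degree $e\le\beta$ over $K^\ab$, and each of its $e$ conjugates is a zero of $s_\tau$ of order at least $\mu$. Thus $h(s)\ge\mu e\hh(R)$, and Theorem \ref{thm AZ} concludes the proof.
\end{proof}

\begin{lmm}\label{lmm points}
Let $s\in E\setminus\{0\}$ and $\mu>0$. Let $\Sigma\subset S(\overline K)$ be a finite set at which $s$ vanishes to order at least $\mu$. Suppose that no component of $\dv s$ of multiplicity at least $\mu/2$ meets $\Sigma$. Then $\#\Sigma\le4abT^2/\mu^2$.
\end{lmm}

\begin{proof}
Work over $\overline K$. Let $R=\sum e_iW_i$ be the part of $\dv s$ with multiplicities $e_i<\mu/2$, and let $m_i(x)$ be the multiplicity of $W_i$ at $x$. For $i\ne j$ we have $W_i\cdot W_j\ge\sum_xm_i(x)m_j(x)$. Moreover $-K_S\cdot W_i\ge0$, and $-K_S\cdot W_i\ge2$ if $W_i$ is rational. By adjunction, $W_i^2\ge\sum_xm_i(x)(m_i(x)-1)$.

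For $x\in\Sigma$, the number $m(x)=\sum e_im_i(x)$ is at least $\mu$. Therefore
\[R^2\ge\sum_{x\in\Sigma}m(x)\bigl(m(x)-\mu/2\bigr)\ge\#\Sigma\cdot\mu^2/2.\]
The surface $S$ is homogeneous, so effective divisors are nef and $R^2\le L^2=2abT^2$.
\end{proof}

\section{The differential of a division point}\label{section 3}
Let $v$ be a finite place of $K$. Put $\val=-\log|\cdot|_v$, and let $\OO_v\subset\overline{\OO_v}$ be the rings of integers of $K_v\subset\overline{K_v}$. For $\xi$ in the module of differentials $\Omega_{\overline{\OO_v}/\OO_v}$, put
\[\ord\xi=\inf\{\val\alpha:\ \alpha\in\overline{\OO_v},\ \alpha\xi=0\}.\]
Then $\ord(\xi+\xi')\le\max\{\ord\xi,\ord\xi'\}$ and $\ord\xi-\val\alpha\le\ord(\alpha\xi)\le\ord\xi$.

A point $x\in B(\overline{K_v})$ extends to an $\overline{\OO_v}$-point of the model of $\overline B$. Let $\eta$ be a local generator of the differentials of this model near that point, and put $j_v(x)=\ord(x^*\eta)$. One can take $\eta=\omega_B$ unless $B=\G_m$ and $|x|_v\ne1$. In that case $x^*\eta$ is $dx$ or $d(x^{-1})$. For $x\in B(\overline K)$ put
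\[J(x)=\sum_{v\nmid\infty}n_v\langle j_v(x)\rangle.\]

If $\pi\in\End(B)$ has prime degree $p$, then
\begin{equation}\label{eq Jpi}
J(\pi x)\ge J(x)-\log p-2p\,\hh(x).
\end{equation}
This follows from $(\pi x)^*\omega_B=\pi\cdot x^*\omega_B$ on an elliptic curve, and from $d(x^p)=px^{p-1}dx$ on $\G_m$.

Let $\mathfrak l$ be the prime of $\End(B)$ below $v$. Write $\ell$ for its residue characteristic, $q$ for its norm and $\lambda$ for the least valuation of its elements, so that $\lambda\le\log\ell$. The formal group $\widehat B$ of $B$ at $v$ is a Lubin--Tate module over the completion of $\End(B)$ at $\mathfrak l$. We need two facts from \cite[Th\'eor\`eme 1 and \S2]{Fo}.
\begin{enumerate}[(F1)]
\item If $t$ generates over $\OO_v$ the ring of integers of a finite extension of $K_v$, then $\ord(dt)$ is the valuation of the different of that extension.
\item If $\tau\in B_\tors$ has annihilator $\mathfrak l^i$ with $i\ge1$, then $\ord(\tau^*\omega_B)\ge i\lambda-\lambda/(q-1)-\delta_v$. Here $\delta_v$ is the valuation of the different of $K_v/\Q_\ell$.
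\end{enumerate}

\begin{prop}\label{prop J}
Let $\varphi\in\End(B)$ have degree $N$, and let $\varphi y=P$. Then
\[J(y)\ge\tfrac1\nu\log N-C\bigl(1+w(N)\bigr).\]
\end{prop}

\begin{proof}
The product formula gives $\sum_{v\nmid\infty}n_v\val\varphi=\frac1\nu\log N$. So we must bound $\val\varphi-\langle j_v(y)\rangle$ from above. Since $j_v\ge0$, we may assume that $\val\varphi=m\lambda$ with $m\ge1$.

\underline{A bound at every place.} Put $\epsilon_v=\delta_v+\bigl|\log|P|_v\bigr|$ if $B=\G_m$, and $\epsilon_v=\delta_v$ otherwise. This is zero for almost all $v$. Put $\rho=\lambda/(q-1)+\epsilon_v$.

Let $y'$ and $y'+\tau$ lie in $\varphi^{-1}(P)$, and suppose that the $\mathfrak l$-primary part of $\tau$ has annihilator $\mathfrak l^i$ with $i\ge1$. The other primary parts are killed by an endomorphism which is a unit at $v$, so they do not contribute to $\tau^*\omega_B$. On an elliptic curve we have $(y'+\tau)^*\omega_B-y'^*\omega_B=\tau^*\omega_B$. On $\G_m$ we have $d(y'\tau)-\tau\,dy'=y'\,d\tau$, after inverting if necessary so that $y'$ is integral. In both cases (F2) yields
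\[\max\{j_v(y'),j_v(y'+\tau)\}\ge i\lambda-\rho.\]
For $1\le i\le m$, the points of $\varphi^{-1}(P)$ with $j_v<i\lambda-\rho$ therefore lie in a single coset of a subgroup of index $q^{m-i+1}$ in $B[\varphi]$. By Lemma \ref{lmm Kummer}, they make up a proportion at most $Cq^{-(m-i+1)}$ of the conjugates of $y$. Now $m\lambda-\rho-j_v(y')$ is at most $\lambda$ times the number of $i\in\{1,\dots,m\}$ with $j_v(y')<i\lambda-\rho$. Taking the mean, we get
\begin{equation}\label{eq defect}
\val\varphi-\langle j_v(y)\rangle\le C\,\frac{\log\ell}{q}+\epsilon_v.
\end{equation}

\underline{Ordinary places above a prime $\ell\notin\W$.} Apart from finitely many $v$, we may assume that $\ell>2$ and $\epsilon_v=0$. Here $\widehat B$ has height one. The group of $\overline{\OO_v}$-points of $B$ is the direct sum of the points of $\widehat B$ and of the torsion prime to $\mathfrak l$. The second summand is divisible and defined over $K_v^\nr$.

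Let $t_0\in\ell\OO_v$ and $t$ be the formal parameters of the components of $P$ and $y$ in $\widehat B$. We have $\ell\widehat B(\ell\OO_v)=\widehat B(\ell^2\OO_v)$ and $P\notin\ell B(K_v^\nr)$. Hence $t_0$ is a uniformiser of $K_v$. Let $[\varphi]$ be the power series of $\varphi$ on $\widehat B$. By Weierstrass preparation, $[\varphi]-t_0$ is a unit times an Eisenstein polynomial, of which $t$ is a root. By (F1),
\[j_v(y)=\ord(dt)=\val\,[\varphi]'(t)=\val\varphi.\]
The last equality comes from $\varphi^*\omega_B=\varphi\,\omega_B$. The same holds for every conjugate of $y$, so these places contribute nothing.

We apply \eqref{eq defect} at the remaining places. The finitely many exceptional ones contribute $O(1)$. The other supersingular places have $q=\ell^2$, so their total is also $O(1)$. The places above Wieferich primes contribute $O(w(N))$.
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{section 4}

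\subsection{Metric inequalities}\label{ss 4.1}
Let $s\ne0$ be a section of $L$ vanishing to order exactly $t$ at a point $x=(x_1,x_2)$ of $\G$. Its leading form at $x$ can be written $\sum_ic_i\,\omega_B^i\,\omega_H^{t-i}$, with each $c_i$ in the fibre $L_x$. Let $i$ be minimal with $c_i\ne0$. We call $(t,i)$ the \emph{index} of $s$ at $x$, and put $c(s,x)=c_i$.

For each odd prime $p$ which splits completely in $K$, choose a place $v_p\mid p$. The Frobenius endomorphisms of the reductions of $B$ and $H$ at $v_p$ lift to endomorphisms $\pi\in\End(B)$ and $\pi'\in\End(H)$ of degree $p$. We put $F_p=(\pi,\pi')$. If $H=B$, then $\pi'=\pi$.

\begin{lmm}\label{lmm finite}
Let $v$ be finite, and let $s\in E\otimes K_v$ have index $(t,i)$ at $x\in\G(\overline{K_v})$.
\begin{enumerate}[i)]
\item We have $\log\|c(s,x)\|\le\log\|s\|_v-i\,j_v(x_1)$.
\item Suppose that $v=v_p$, that $x=F_pz$, and that $s$ vanishes at $z$ to order at least $T\ge t$. Then
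\[\log\|c(s,x)\|\le\log\|s\|_v-i\,j_v(x_1)-(T-t)\log p.\]
\end{enumerate}
\end{lmm}

\begin{proof}
After scaling we may assume $\|s\|_v=1$, so that $s$ extends to the model of $S$ over $\OO_v$. Choose an affine neighbourhood $\operatorname{Spec}R$ of the reduction of $x$ on which $L$ is trivial, and on which the differentials of the two factors have generators $\eta_B,\eta_H$. Then $s$ becomes an element $f\in R$. At the point $x$, the forms $\eta_B$ and $\eta_H$ are integral multiples of $\omega_B$ and $\omega_H$. So it is enough to bound the leading coefficient with respect to $\eta_B,\eta_H$.

Take a finite extension of $K_v$ over which $x$, and in case ii) also $z$, is defined. Its ring of integers has the form $\OO=\OO_v[\vartheta]$. Let $p$ be the residue characteristic. Put $R'=R[Y,Y']$ and let $I$ be the kernel of the surjection $R'\to\OO$ given by evaluation at $(x,\vartheta^p,\vartheta)$.

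Both rings are regular. Hence $I/I^2$ is a free $\OO$-module and $I^m/I^{m+1}=\mathrm{Sym}^m(I/I^2)$ for all $m$. In particular these quotients have no torsion, and so $f\in I^t$. The conormal sequence
\[0\longrightarrow I/I^2\longrightarrow\OO\eta_B\oplus\OO\eta_H\oplus\OO\,dY\oplus\OO\,dY'\longrightarrow\Omega_{\OO/\OO_v}\]
is exact, because its first map becomes an isomorphism after inverting $p$. It identifies the class of $f$ in $\mathrm{Sym}^t(I/I^2)$ with the leading form of $f$.

Choose a triangular basis of $I/I^2$, whose first two vectors are
\[e_1=\alpha\,\eta_B,\qquad e_2=\alpha'\eta_B+\alpha''\eta_H.\]
Since $\alpha$ kills $x_1^*\eta_B$, we have $\val\alpha\ge j_v(x_1)$. The leading form involves neither $dY$ nor $dY'$, so it equals $\sum_mu_me_1^me_2^{t-m}$ with $u_m\in\OO$. The least $m$ with $u_m\ne0$ is $i$, and the coefficient of $\eta_B^i\eta_H^{t-i}$ is $u_i\,\alpha^i\,\alpha''^{\,t-i}$. This proves i).

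For ii) we must show that $p^{T-t}$ divides $u_i$. Let $I_0$ be the kernel of evaluation $R[Y]\to\OO$ at $(z,\vartheta)$. As above, $f\in I_0^T$. Since $F_p$ lifts the absolute Frobenius, every $g\in R[Y]$ satisfies
\[g(x,\vartheta^p)\equiv g(z,\vartheta)^p\pmod{p\OO}.\]
Thus $I_0\subset pR'+I$, and we can write $f=\sum_{m=0}^Tp^{T-m}f_m$ with $f_m\in I^m$.

Suppose that $m<t$ and that $f_0=\dots=f_{m-1}=0$. Then $p^{T-m}f_m\in I^{m+1}$, so $f_m\in I^{m+1}$. We may therefore replace $f_m$ by $0$ and $f_{m+1}$ by $f_{m+1}+pf_m$. By induction we reach $f\equiv p^{T-t}f_t\bmod I^{t+1}$, as required.
\end{proof}

\begin{lmm}\label{lmm infinite}
Let $v$ be archimedean, and let $s\in E\otimes K_v$ have index $(t,i)$ at $x\in\G(\overline{K_v})$. If $N\ge\max\{1,a\}$ and $b\ge1$, then
\[\log\|c(s,x)\|\le\log\|s\|_v+CT+\tfrac i\nu\log N+(t-i)\log b.\]
\end{lmm}

\begin{proof}
Pull $L_B$ back to the disc $|u|\le1$ by $u\mapsto x_1+\exp(u)$, where $\omega_B=du$. The pull-back has a holomorphic frame $e$ with $\bigl|\log\|e(u)\|\bigr|\le C|u|^\nu$. On $\G_m$ this holds because $\log^+|x_1e^u|$ is $1$-Lipschitz in $u$. On an elliptic curve it holds because the curvature is constant. The same applies to $H$. The lemma is now Cauchy's inequality on the polydisc of radii $N^{-1/\nu}$ and $1/b$.
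\end{proof}

Let $s\in E$ have index $(t,i)$ at $x\in\G(\overline K)$, and let $N$ and $b$ be as in Lemma \ref{lmm infinite}. The product formula gives $\sum_vn_v\langle\log\|c(s,x)\|\rangle=-T(a\hh(x_1)+b\hh(x_2))$. The two lemmas therefore yield
\begin{equation}\label{eq Liouville}
0\le h(s)+T\bigl(a\hh(x_1)+b\hh(x_2)+C\bigr)+i\Bigl(\tfrac1\nu\log N-J(x_1)\Bigr)+(t-i)\log b.
\end{equation}
If $x=F_pz$ and $s$ vanishes at $z$ to order at least $T\ge t$, the left-hand side can be replaced by $(T-t)\log p/[K:\Q]$.

\subsection{Descent}\label{ss 4.2}
Let $n,y,Q$ be as in Theorem \ref{thm main}, and write $d_0$ for the degree called $d$ there. Let $C_0$ be a constant which is large in terms of $K,B,H,P$. The constants $c,C$ do not depend on it. Put
\[X=\bigl\lceil C_0(\log2d_0+w(n))\bigr\rceil,\qquad M=X^{19},\qquad\varepsilon=X^{-73},\qquad N_0=d_0/\varepsilon.\]
It is enough to prove that $d_0\hh_\Lambda(Q)>\varepsilon$. We assume the contrary.

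Consider triples $(\varphi,y,Q)$ in which $\varphi\in\End(B)$ divides $2^mn$ for some $m$, $\varphi y=P$, and $Q\in H(\overline K)\setminus\Lambda$. To such a triple attach
\[z=(y,Q),\qquad N=\deg\varphi,\qquad D=[K(z):K],\qquad d=D/N.\]
Lemma \ref{lmm Kummer} gives $d\ge c$. Call the triple \emph{small} if
\[N\ge N_0,\qquad d\le d_0,\qquad d\,\hh_\Lambda(Q)\le\varepsilon.\]
Small triples exist: divide the given $y$ by a large power of $2$. From now on, $(\varphi,y,Q)$ is a small triple with $D$ minimal.

Subtracting $\psi y$ from $Q$, with $\psi\in\Hom(B,H)$, changes neither $D$ nor $\hh_\Lambda(Q)$. If $H=B$, then $\End(B)\,y$ is a lattice in $\Lambda\otimes\mathbb R$. So for each $x\in\Lambda$ there is $\psi$ with $\hh(x-\psi y)\le C\hh(y)\le C/N$. If $H\ne B$, then $\hh_\Lambda=\hh$. In both cases we can arrange that $\hh(Q)\le2\hh_\Lambda(Q)+C/N$. Hence
\begin{equation}\label{eq small}
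\hh(y)=\hh(P)/N,\qquad\hh(Q)\le C\varepsilon/d.
\end{equation}

\begin{prop}\label{prop descent}
There is a set $\mathcal P$ of at least $cM/\log M$ primes $p\in[M/2,M]$, split completely in $K$, such that $[K(F_pz):K]=D$.
\end{prop}

\begin{proof}
By Chebotarev's theorem, at least $cM/\log M$ primes in this interval split completely. We discard two sets of them.

First, Lemma \ref{lmm Kummer} gives $[K(z)\cap K^\ab:K]=D/[K^\ab(z):K^\ab]\le Cd_0$. The fields $K(\ker F_p)$ are abelian and linearly disjoint over $K$. So $K(z)\cap K(\ker F_p)\ne K$ for at most $\log_2(Cd_0)$ primes, and we discard these. Second, if $N<MN_0$, we discard the primes dividing $N$. In all we lose at most $CX$ primes.

Let $p$ be one of the remaining primes and put $K'=K(\ker F_p)$. Let $U$ be the group of $\tau\in\ker F_p=B[\pi]\times H[\pi']$ such that $z+\tau$ is conjugate to $z$ over $K'$. As $K(z)$ and $K'$ are linearly disjoint over $K$, the group $U$ is stable under $\Gal(K'/K)$, and
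\[\#U=[K'(z):K'(F_pz)]=[K(z):K(F_pz)].\]
We assume $U\ne0$ and find a small triple of lower degree.

\underline{First case}: $U$ contains $0\times H[\pi']$. Then $(y,\pi'Q)$ has degree at most $D/p$, and $\hh_\Lambda(\pi'Q)=p\,\hh_\Lambda(Q)$. The triple $(\varphi,y,\pi'Q)$ is small, which contradicts minimality.

\underline{Second case}: $U$ is the graph of a Galois-equivariant homomorphism $u:B[\pi]\to H[\pi']$. We claim that $u$ is induced by some $\psi\in\Hom(B,H)$. If $H=B$, then $u$ is multiplication by an integer.

If $H\ne B$, we show that $u=0$ by comparing ramification above $p$. The module $\mu_p$ is ramified at every place above $p$. On an elliptic curve, the kernel of $\pi$ is ramified exactly at those places above $p$ which divide $\pi$, and these are not all of them. If $B$ and $H$ are both elliptic, their CM fields differ and $p$ splits completely in the compositum, so $\pi$ and $\pi'$ do not have the same prime divisors. In every case the Galois modules $B[\pi]$ and $H[\pi']$ of order $p$ are not isomorphic. Hence $u=0$, and we take $\psi=0$.

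Put $Q'=Q-\psi y$. The $p$ points $(y+\tau,Q')$ with $\tau\in B[\pi]$ are conjugate over $K$. In particular $\varphi$ kills $B[\pi]$, so $\varphi=\varphi'\pi$ and $p\mid N$. Since $p$ was not discarded, $N\ge MN_0$. The triple $(\varphi',\pi y,Q')$ thus has $\deg\varphi'=N/p\ge N_0$ and degree at most $D/p$. It is small, which is again a contradiction.
\end{proof}

\subsection{The auxiliary section}\label{ss 4.3}
We choose
\[a=N/M^2,\qquad b=X^{16}M^2d,\qquad\text{so that}\qquad ab=X^{16}D.\]
Then $a\le N$ and $b\ge1$. Let $x$ be $z$ or one of the points $F_pz$ with $p\in\mathcal P$. Since $X^{16}M^3\varepsilon=1$, the bounds \eqref{eq small} give
\[a\hh(x_1)+b\hh(x_2)\le M\bigl(a\hh(y)+b\hh(Q)\bigr)\le C.\]
We also have $w(N)\le w(n)+1$ and $N\ge M$. By Proposition \ref{prop J} and \eqref{eq Jpi}, the two numbers $\frac1\nu\log N-J(x_1)$ and $\log(4Xb)$ are at most $C(\log2d_0+w(n)+\log X)$. For $C_0$ large they are at most $X$. At each of these points $x$, inequality \eqref{eq Liouville} therefore becomes
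\begin{equation}\label{eq final}
0\le h(s)+CT+tX.
\end{equation}
The level $N$ has now disappeared from the estimate.

\begin{prop}\label{prop section}
For $T$ large, there is $s\in E\setminus\{0\}$ with $h(s)\le2TX^{-15}$ which vanishes to order at least $T/X$ at $F_pz$ for every $p\in\mathcal P$.
\end{prop}

\begin{proof}
Order the indices $(t,i)$ lexicographically. Filter $E$ by the index at $z$, ending with the space of sections that vanish at $z$ to order at least $T$. There are $T(T+1)/2$ successive quotients. The leading coefficient embeds each of them in $L_z$, which has dimension $D$ over $K$. So the last space has codimension $r'\le DT(T+1)/2$, while $r\ge X^{16}DT^2$.

Take a non-zero class in one of the quotients. All its representatives over $K_v$ have the same index and the same leading coefficient at each conjugate of $z$. Lemmas \ref{lmm finite} i) and \ref{lmm infinite} therefore hold with the quotient norms, and so does \eqref{eq final}. The class thus has height at least $-T(X+C)$. Lemma \ref{lmm Siegel} now gives a section $s\ne0$ which vanishes at $z$ to order at least $T$ and satisfies
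\[h(s)\le(X+C)X^{-16}\,T+o(T)\le2TX^{-15}.\]

Suppose that $s$ has order $t<T/X$ at some $F_pz$. The sharper form of \eqref{eq Liouville} gives
\[\frac{T\log(M/2)}{2[K:\Q]}\le\frac{(T-t)\log p}{[K:\Q]}\le h(s)+CT+tX\le CT.\]
This is false when $C_0$ is large.
\end{proof}

\subsection{End of the proof}
Let $s$ be the section of Proposition \ref{prop section}. Let $\Sigma$ be the set of all $K$-conjugates of the points $F_pz$ with $p\in\mathcal P$. The first coordinate of $F_pz$ has height $p\,\hh(y)$, so different primes give disjoint orbits. By Proposition \ref{prop descent}, $\#\Sigma=D\cdot\#\mathcal P$.

We claim that no $K$-irreducible component $W$ of $\dv s$ of multiplicity at least $T/(2X)$ meets $\Sigma$. Suppose that such a component contains $F_pz=(\pi y,\pi'Q)$.

\underline{First case}: $W$ is a union of fibres over $\overline B$. By Lemma \ref{lmm Kummer}, the number of these fibres is $[K(\pi y):K]\ge cN/M$. Comparing degrees in the direction of $B$, we get
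\[\frac{cN}{M}\cdot\frac{T}{2X}\le aT=\frac{NT}{M^2}.\]
This is false for $C_0$ large, since $M=X^{19}$.

\underline{Second case}: $W$ has degree $\beta\ge1$ over $\overline B$. Then $\beta T/(2X)\le bT$, so $\log2\beta\le\log(4Xb)\le X$.

The point $F_pz$ lies on no torsion coset of dimension one. Indeed, if $H=B$, such a coset would give a non-trivial relation $\psi y+\psi'Q=0$ with $\psi,\psi'\in\End(B)$. If $H\ne B$, it would force $y$ or $Q$ to be torsion. Both are impossible, because $y$ has infinite order and $Q\notin\Lambda$.

Lemma \ref{lmm curve} therefore applies to $W$ and gives $h(s)\ge c\,TX^{-14}$. For $C_0$ large this contradicts $h(s)\le2TX^{-15}$. The claim is proved.

We can now apply Lemma \ref{lmm points} with $\mu=T/X$. It yields
\[D\cdot\#\mathcal P\le4abX^2=4X^{18}D.\]
But $\#\mathcal P\ge cX^{19}/\log X$, which exceeds $4X^{18}$ when $C_0$ is large. This contradiction shows that the original point satisfies $d_0\hh_\Lambda(Q)>X^{-73}$. Theorem \ref{thm main} follows. \qed

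\begin{thebibliography}{99}
\bibitem{Am} F. Amoroso, \emph{On a conjecture of G. R\'emond}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016), 599--608.
\bibitem{AD} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. reine angew. Math. 513 (1999), 145--179.
\bibitem{AZ} F. Amoroso and U. Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000), 711--727.
\bibitem{Be} D. Bertrand, \emph{Galois representations and transcendental numbers}, in New advances in transcendence theory, Cambridge Univ. Press, 1988, 37--55.
\bibitem{Bo} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque 237 (1996), 115--161.
\bibitem{CD} S. Checcoli and G. A. Dill, \emph{New evidence for R\'emond's generalisation of Lehmer's conjecture}, arXiv:2506.18776.
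\bibitem{CDPT} A. Conti, I. Del Corso, A. Plessis and L. Terracini, \emph{Small points in radical extensions of number fields}, arXiv:2607.29208.
\bibitem{DH} S. David and M. Hindry, \emph{Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M.}, J. reine angew. Math. 529 (2000), 1--74.
\bibitem{Do} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.
\bibitem{Fo} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982), 379--409.
\bibitem{Gr} R. Grizzard, \emph{Remarks on R\'emond's generalized Lehmer problems}, arXiv:1710.11614.
\bibitem{Hi} M. Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. 94 (1988), 575--603.
\bibitem{JT} P. K. Jha and R. Thangadurai, \emph{Heights in algebraic extensions of bounded root discriminant}, arXiv:2612.33963.
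\bibitem{La} M. Laurent, \emph{Minoration de la hauteur de N\'eron--Tate}, S\'eminaire de th\'eorie des nombres, Paris 1981--82, Progr. Math. 38 (1983), 137--151.
\bibitem{Ma} E. M. Matveev, \emph{A relationship between the Mahler measure and the discriminant of algebraic numbers}, Math. Notes 59 (1996), 293--297.
\bibitem{Pl} A. Plessis, \emph{Points de petite hauteur sur une vari\'et\'e semi-ab\'elienne de la forme $\G_m^n\times A$}, arXiv:1901.07980.
\bibitem{Ra} N. Ratazzi, \emph{Th\'eor\`eme de Dobrowolski--Laurent pour les extensions ab\'eliennes sur une courbe elliptique \`a multiplication complexe}, Int. Math. Res. Not. 2004, no. 58, 3121--3152.
\bibitem{Re} G. R\'emond, \emph{G\'en\'eralisations du probl\`eme de Lehmer et applications \`a la conjecture de Zilber--Pink}, Panor. Synth\`eses 52 (2017), 243--284.
\bibitem{Ri} K. Ribet, \emph{Kummer theory on extensions of abelian varieties by tori}, Duke Math. J. 46 (1979), 745--761.
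\bibitem{Se} J.-P. Serre, \emph{Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques}, Comment. Math. Helv. 88 (2013), 541--554.
\bibitem{Zh} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995), 281--300.
\end{thebibliography}

\end{document}
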